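\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\hE{\widehat{\mathbb E}}
\def\hP{\widehat{\mathbb P}}
\def\EE{\mathcal E}
\def\ZZ{\mathcal Z}
\def\CC{\mathcal C}
\def\b{\beta}
\def\s{\sigma}
\def\g{\gamma}
\def\e{\epsilon}
\def\la{\lambda}
\def\TV{\mathrm{TV}}

\begin{document}
\title{The dynamical transition in $p$-spin SK models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bovier and Schertzer \cite{BS} showed that the high-temperature free energy of the Ising $p$-spin model has very small Gaussian fluctuations, which give no sign of a phase transition. Physicists have long predicted that this phase nevertheless contains a glass transition, at an explicit inverse temperature $\b_d$. We prove this for every $p\ge3$. First, the equilibrium autocorrelation of Glauber dynamics decays to zero if $\b<\b_d$, and to the predicted positive plateau from $\b_d$ up to the static transition. Second, simulated annealing samples the Gibbs measure in total variation in polynomial time for every $\b<\b_d$, and falls out of equilibrium beyond $\b_d$. Third, $\b_d$ is the threshold for shattering.
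\end{abstract}
\maketitle

\section{\bf Introduction}

Fix $p\ge3$. The $p$-spin Sherrington--Kirkpatrick (SK) model on $S_N\equiv\{-1,1\}^N$ has the \emph{Hamiltonian}
\[
H_N(\s)\equiv a_N\sum_{A\subset\{1,\dots,N\},\,|A|=p}J_A\s_A,\qquad
\s_A\equiv\prod_{i\in A}\s_i,\qquad a_N\equiv\sqrt N\binom Np^{-1/2},
\]
where the $J_A$ are independent standard normal variables. In terms of the \emph{overlap} $R(\s,\tau)\equiv N^{-1}\sum_i\s_i\tau_i$, its covariance is $Nf_N(R(\s,\tau))$, with $f_N(x)=x^p+O(1/N)$. The \emph{partition function} and the \emph{Gibbs measure} are
\[
Z_N(\b)\equiv2^{-N}\sum_\s e^{\b H_N(\s)},\qquad G_\b(\s)\equiv 2^{-N}e^{\b H_N(\s)}/Z_N(\b).
\]
With $X$ standard normal, set
\[
\xi(q)\equiv\b^2q^p,\qquad \psi(\g)\equiv\E\tanh(\g+\sqrt\g X),\qquad
V(r)\equiv\frac12\int_0^r\xi''(s)\big(\psi(\xi'(s))-s\big)\,ds .
\]
Let $\b_c$ be the largest $\b$ for which $V\le0$ on $[0,1]$. This is the static transition: the quenched and annealed free energies agree exactly when $\b\le\b_c$ \cite{Chen}.

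In part of this range, Bovier, Kurkova and L\"owe \cite{BKL} proved a central limit theorem for the free energy. Bovier and Schertzer \cite{BS} enlarged that part and resolved the fluctuations on a second scale. They also pointed out that, unlike for $p=2$, these fluctuations do not detect any transition. The model owes its role in the theory of glasses to a transition that is invisible in the free energy. Kirkpatrick and Thirumalai \cite{KT} predicted that the dynamics stops being ergodic strictly before $\b_c$; see also \cite{FP,MR}. The predicted order parameter is the largest solution $q_*(\b)\in[0,1)$ of
\begin{equation}\label{fix}
q=\psi(\xi'(q)).
\end{equation}
It vanishes for $\b<\b_d$ and jumps to a positive value at $\b_d$, where
\begin{equation}\label{bd}
\b_d^2\equiv\min_{\g>0}\frac{\g}{p\,\psi(\g)^{p-1}}.
\end{equation}
At $\b=\b_d$ we have $V<0$ on $(0,1]$. Since $\psi(\g)\le\g$ and $p\ge3$, this persists for slightly larger $\b$, so $\b_d<\b_c$. Call $\b>\b_d$ \emph{regular} if $q_*(\b)$ is a simple root of \eqref{fix}. The function in \eqref{bd} is analytic and diverges at $0$ and $\infty$, so all but finitely many $\b\in(\b_d,\b_c)$ are regular.

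In \emph{Glauber dynamics}, each spin is resampled at rate one from its conditional law under $G_\b$. Start this process from $\s(0)\sim G_\b$ and put $R_t\equiv R(\s(0),\s(t))$. The symbols $\P$ and $\E$ refer to the couplings and the process together. Our first result confirms the prediction.

\begin{theorem}\label{T1}
For all $p\ge3$ and $\b<\b_c$,
\[
\lim_{t\uparrow\infty}\limsup_{N\uparrow\infty}\E\,|R_t-q_*(\b)|=0 .
\]
If $\b\in(\b_d,\b_c)$ is regular, there is $c>0$ such that $R_{t_N}\to q_*(\b)$ in probability whenever $t_N\to\infty$ and $t_N\le e^{cN}$.
\end{theorem}

It is natural to ask whether equilibrium can be reached in the first place. \emph{Simulated annealing} of duration $T$ starts from a uniform configuration and runs Glauber dynamics at inverse temperature $\b t/T$ at time $t\in[0,T]$. It makes $NT$ spin updates on average. Let $\mu_t$ be its law at time $t$, given the couplings.

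\begin{theorem}\label{T2}
Let $p\ge3$.
\begin{itemize}
\item[(i)] If $\b<\b_d$, there is $K=K(p,\b)$ such that, for all $T\ge N^{7/2}$,
\[
\sup_{t\le T}\E\|\mu_t-G_{\b t/T}\|_\TV\le KN^{-1/8}.
\]
\item[(ii)] If $\b>\b_d$, there is $c>0$ such that, for every sequence $T=T_N\le e^{cN}$,
\[
\liminf_{N\uparrow\infty}\ \sup_{t\le T}\E\|\mu_t-G_{\b t/T}\|_\TV\ge\tfrac12 .
\]
\end{itemize}
\end{theorem}

The transition also has a geometric description. Say that $G_\b$ is \emph{$c$-shattered} if there are sets $\CC_j\subset S_N$ and points $x_j\in[-1,1]^N$ with the following properties:
\begin{itemize}
\item $G_\b(\bigcup_j\CC_j)\ge1-e^{-cN}$, while $G_\b(\CC_j)\le e^{-cN}$ for each $j$;
\item distinct sets are at Hamming distance at least $cN$;
\item $R(\s,x_j)\ge c$ for all $\s\in\CC_j$.
\end{itemize}

\begin{theorem}\label{T3}
Let $p\ge3$. If $\b_d<\b<\b_c$, there is $c>0$ such that $G_\b$ is $c$-shattered with probability tending to one. If $\b<\b_d$, this probability tends to zero for every $c>0$.
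\end{theorem}

The main step is a cavity method for the Dirichlet form. It shows that the slowly relaxing part of a spin is controlled by the slowly relaxing part of its cavity field, and it requires no equations of motion. For annealing, we show that the slowly relaxing part of the \emph{total} energy tends to zero. The reason is the one behind the small fluctuations in \cite{BKL,BS}: overlaps are of order $N^{-1/2}$, and they enter through $NR^p$, which is small when $p\ge3$.

For $p=2$ there is no intermediate phase, and a spectral gap has recently been proved at all temperatures above the critical one \cite{OAI}. For $p\ge3$, rapid mixing is known for small $\b$ \cite{ABXY,AJKPV}. Diffusion methods sample in normalised Wasserstein distance at sufficiently high temperature \cite{EMS1}. They are predicted to fail strictly before $\b_d$ \cite{GDKZ}, and the analysis of annealing for spherical spins in \cite{HMRW} stops at a threshold of the same kind. Shattering, under definitions that vary somewhat, is known for large $p$ \cite{GJK,EA}, down to the correct order of $\b_d$ in $p$, and just below $\b_c$ \cite{AES}. For spherical spins, see \cite{BJ,EMS2}; there the dynamics also obeys closed limiting equations \cite{BDG}. To our knowledge, none of the three thresholds above had been established in the Ising model for any fixed $p\ge3$. We do not address mixing in total variation at a fixed temperature, the critical exponents at $\b_d$, or algorithms other than annealing.

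Several of our tools are borrowed. These are planting \cite{ACO}, its combination with the Franz--Parisi potential \cite{FP} as in \cite{EMS2,EA,AES}, gradient estimates in the style of Bakry and \'Emery \cite{BE}, and the variational treatment of resolvents that goes back to \cite{KV}. The splitting argument in Section 4 is a form of the regularity lemma of \cite{BC}.

Sections 2, 3 and 4 prove Theorems \ref{T1}, \ref{T2} and \ref{T3}. The appendix lists the known facts that we use.

\section{\bf Proof of Theorem \ref{T1}.}

For $N-N^{1/4}\le n\le N$, let $H_n$ be the sum of the terms of $H_N$ with $A\subset\{1,\dots,n\}$, viewed as a function on $S_n$. We keep the factor $a_N$, and normalise overlaps on $S_n$ by $n$. Define the unnormalised measure
\[
\pi_n(\s)\equiv2^{-n}e^{\b H_n(\s)}/\,\E e^{\b H_n(\s)},\qquad
\ZZ\equiv\pi_N(1)=Z_N(\b)/\E Z_N(\b).
\]
Under the \emph{planted law} $\hP_n$, the pair $(J,\s(0))$ has law $\P(dJ)\pi_n(\s)$, and $\s(\cdot)$ is the Glauber dynamics of $\b H_n$. Given $J$, the process is stationary. Given $\s(0)$, we have $J_A=W_A+\b a_N\s_A(0)$ with independent standard normal $W_A$. By gauge symmetry we may take $\s(0)=(1,\dots,1)$ when convenient. The index $n$ is dropped if $n=N$.

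Let $\partial_if$ be half the difference of the values of $f$ at $\s_i=1$ and $\s_i=-1$. Put $h_i\equiv\partial_iH_n$, $h_{ij}\equiv\partial_i\partial_jH_n$ and $m_i\equiv\tanh\b h_i$. The generator and the Dirichlet form are
\[
Lf=\sum_i(m_i-\s_i)\partial_if,\qquad \EE_n(f)=\sum_i\pi_n\big((1-m_i^2)(\partial_if)^2\big),
\]
and $P_t\equiv e^{tL}$. Every power of $R(\s,\tau)$ is a non-negative combination of products $\s_B\tau_B$. By the spectral theorem,
\begin{equation}\label{mono}
\hE_nR_t^k\ \text{ is non-negative and non-increasing in }t\in[0,\infty],
\end{equation}
where $t=\infty$ refers to two independent Gibbs samples. Set $C_N(\b,t)\equiv\hE R_t$.

The letters $K,c$ denote positive constants independent of $N$, which may change from line to line, and $N$ is always large. Constants implicit in $\lesssim$ depend only on $p$ and an upper bound for $\b$. We write $\rho\equiv|R|+N^{-1/2}$. Newton's identities give, for $l\le p$,
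\begin{equation}\label{newton}
\Big|\sum_{|B|=l}\s_B\tau_B\Big|\lesssim(N\rho)^l,
\end{equation}
because the $i$-th power sum of the numbers $\s_j\tau_j$ is at most $(N\rho)^i$ in absolute value.

Finally, for $\b>\b_d$ let $q_-(\b)\equiv\sup\{q\in[0,1]:\psi(\xi'(q))>q\}$. This is a positive solution of \eqref{fix}. It equals $q_*(\b)$ if $\b$ is regular, and $q_-(\b')\ge q_*(\b)$ whenever $\b'>\b\ge\b_d$.

The theorem follows from the next two statements.

\begin{proposition}\label{key}
\begin{itemize}
\item[(i)] For all $\b\ge0$ and $\e>0$ there is $t_0$ such that, for large $N$, all $n$ as above and all $t\in[t_0,\infty]$,
\[
\hP_n\big(|R_t|>q_*(\b)+\e\big)\le N^{-10}.
\]
This holds uniformly for $\b$ in a compact subset of $[0,\b_d)$.
\item[(ii)] For $\b>\b_d$ there are $c>0$ and an odd integer $k$ such that $\hE R_t^k\ge q_-(\b)^k-o(1)$, uniformly in $t\le e^{cN}$.
\item[(iii)] For $\b<\b_c$, $\E|\ZZ-1|\to0$. Equivalently, $\|\P-\hP\|_\TV\to0$.
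\end{itemize}
\end{proposition}

Part (iii) is essentially known \cite{Chen}, and in the range of \cite{BS} it follows from their first theorem. We include a short proof.

\begin{lemma}\label{conc}
Fix $t,\e>0$. Uniformly in $n$ and for $\b,\b'$ in a bounded set,
\[
\hP_n\big(|R_t-C_N(\b,t)|>\e\big)\le e^{-c\sqrt N},\qquad
|C_N(\b,t)-C_N(\b',t)|\le K_t|\b-\b'|+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T1}]
By (iii) we may work under $\hP$. If $\b'>\b\ge\b_d$, then (ii) and Lemma \ref{conc} give $\liminf_NC_N(\b',t)\ge q_-(\b')\ge q_*(\b)$. Letting $\b'\downarrow\b$, we get $\liminf_NC_N(\b,t)\ge q_*(\b)$ for every $t$. For $\b<\b_d$ this is trivial. Together with (i) and Lemma \ref{conc}, it proves the first assertion. For regular $\b$, (i) and (ii) say that $|R_{t_N}|\le q_*+o(1)$ in probability and $\hE R_{t_N}^k\ge q_*^k-o(1)$. Since $k$ is odd, $R_{t_N}\to q_*$.
\end{proof}

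\subsection{Concentration at fixed times: proof of Lemma \ref{conc}}

Let $\Omega_n$ be the event that the matrix $(h_{ij}(\s))$ has operator norm at most $K_0$ for every $\s$. For unit vectors $u,v$, the variable $\sum u_ih_{ij}(\s)v_j$ is centred Gaussian under $\P$, with variance $O(1/N)$. Planting adds a matrix with entries $O(1/N)$. A union bound over $\s$ and a net of pairs $(u,v)$ gives, for a suitable $K_0$,
\[
\P(\Omega_n^c)+\hP_n(\Omega_n^c)\le e^{-N}.
\]
On $\Omega_n$ we have $\sum_jh_{ij}^2\le K_0^2$. Euler's identity gives $|\nabla H_n|\lesssim\sqrt N$ and $|H_n|\lesssim N$, where $\nabla\equiv(\partial_i)_i$ and $|\cdot|$ is the Euclidean norm. Flipping $\s_i$ changes $h_j$ by $2|h_{ij}|$, and $\ln\cosh$ is Lipschitz. Hence, on $\Omega_n$,
\begin{equation}\label{M}
M_{ij}\equiv\partial_im_j=\b h_{ij}(1-m_j^2)\big(1+O(|h_{ij}|)\big).
\end{equation}

We claim that, on $\Omega_n$,
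\begin{equation}\label{grad}
\max_\s|\nabla P_tf|\le e^{Kt}\max_\s|\nabla f|.
\end{equation}
Put $u_i\equiv\partial_iP_tf$. The product rule $\partial_i(ab)=a\partial_ib+b\partial_ia-2\s_i\partial_ia\,\partial_ib$ gives
\[
\dot u_i=Lu_i-u_i+\sum_jM_{ij}(u_j-2\s_i\partial_ju_i).
\]
Also, $L(u_i^2)-2u_iLu_i=2\sum_j(1-\s_jm_j)(\partial_ju_i)^2$. Completing the square in $\partial_ju_i$, we obtain
\[
\Big(\frac d{dt}-L\Big)|u|^2\le2\,u\cdot Mu+2\sum_iu_i^2\sum_j\frac{M_{ij}^2}{1-\s_jm_j}.
\]
By \eqref{M}, the inner sum is $\lesssim\sum_jh_{ij}^2\lesssim1$. The matrix $M$ has bounded norm, since the error term in \eqref{M} is dominated by $(h_{ij}^2)$, whose row and column sums are bounded. The right-hand side is therefore at most $K|u|^2$, and the maximum principle gives \eqref{grad}.

Now take $\s(0)=(1,\dots,1)$ and $f\equiv n^{-1}\sum_i\s_i$, and let $F\equiv P_tf(\s(0))$. Given couplings in $\Omega_n$, the martingale $s\mapsto P_{t-s}f(\s(s))$ runs from $F$ to $R_t$. By \eqref{grad}, its jumps are at most $K_tN^{-1/2}$ and its predictable quadratic variation is at most $K_t/N$. By Fact III, $|R_t-F|\le\e/3$ outside an event of probability $e^{-c\sqrt N}$.

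Let $P'_t$ be a second dynamics, with local means $m'$. Duhamel's formula and \eqref{grad} give, on $\Omega_n$,
\begin{equation}\label{duh}
|P'_tf-P_tf|\le\int_0^t\max_\s\big|(m'-m)\cdot\nabla P_sf\big|\,ds\le K_tN^{-1/2}\max_\s|m'-m|.
\end{equation}
We use this three times.
\begin{itemize}
\item Changing $J$ to $J'$ changes $\nabla H_n$ by at most $p|J-J'|$, by Cauchy--Schwarz and $a_N^2\binom{N-1}{p-1}=p$. So $F$ is $K_tN^{-1/2}$-Lipschitz on $\Omega_n$. Fact II, applied to a Lipschitz extension, gives $\hP_n(|F-\hE_nR_t|>\e/3)\le e^{-cN}$.
\item Changing $\b$ to $\b'$ with $W$ fixed changes $J$ by at most $|\b-\b'|\sqrt N$, and hence $m$ by $O(|\b-\b'|\sqrt N)$. This gives the second assertion of the lemma.
\item Replacing $H_n$ by $H_{n-1}$ changes $m_n$ by at most $1$ and the other $m_j$ by at most $\b|h_{jn}|$. Thus $|\hE_nR_t-\hE_{n-1}R_t|\le K_tN^{-1/2}$, and so $|\hE_nR_t-C_N(\b,t)|\le K_tN^{-1/4}$.
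\end{itemize}
This proves the lemma. \qed

\subsection{Removing a spin, and proof of part (i) of Proposition \ref{key}}

For $0<\la\le1$ define
\begin{equation}\label{chi}
\|g\|_n^2\equiv\pi_n(g^2)+\la^{-1}\EE_n(g),\qquad
\chi_n(f)\equiv\la\,\pi_n\big(f(\la-L)^{-1}f\big)=\sup_{g\ne0}\frac{\pi_n(fg)^2}{\|g\|_n^2}.
\end{equation}
Let $\theta$ be an independent exponential time of rate $\la$. For any $f$, which may depend on the couplings,
\[
\E\chi_n(f)=\hE_n\big[f(\s(0))f(\s(\theta))\big]\le\hE_nf^2 .
\]
Thus $(\E\chi_n(f))^{1/2}$ is a seminorm. It measures the part of $f$ that has not relaxed by time $1/\la$.

The \emph{cavity field} $z\equiv\b h_n$ is a centred Gaussian field on $S_{n-1}$. It is independent of $H_{n-1}$ and has constant variance $v\le p\b^2$. Put
\[
\Pi f(\s)\equiv\frac12\sum_{s=\pm1}f(\s,s)\,e^{sz(\s)-v/2},
\]
so that $(\Pi f)\pi_{n-1}$ is the marginal of $f\pi_n$. The next lemma is our main tool. Its constant does not depend on $\la$.

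\begin{lemma}\label{cavity}
For every $f$,
\[
\E\chi_n(f)\lesssim\E\chi_{n-1}(\Pi f)+(\la+e^{-N/2})(\hE_nf^4)^{1/2}.
\]
\end{lemma}

\begin{proof}
The event $\Omega_n^c$ contributes at most $e^{-N/2}(\hE_nf^4)^{1/2}$, so we work on $\Omega_n$. Given $g$, let $\bar g(\s)\equiv\sum_sw_s(\s)g(\s,s)$, where $w_s\equiv(1+sm_n)/2$ is the conditional law of the last spin. Then
\begin{equation}\label{split}
\pi_n(fg)=\pi_{n-1}(\bar g\,\Pi f)+\pi_n\big(f(g-\bar g)\big),\qquad \pi_n\big((g-\bar g)^2\big)\le\EE_n(g).
\end{equation}
Since $\Pi1=e^{-v/2}\cosh z\ge e^{-v/2}$,
\begin{equation}\label{dom}
\pi_{n-1}(\s)w_s(\s)\lesssim\pi_n(\s,s).
\end{equation}
In particular, $\pi_{n-1}(\bar g^2)\lesssim\pi_n(g^2)$.

Let $\s^j$ be $\s$ with the spin $j<n$ flipped. We have
\[
\bar g(\s^j)-\bar g(\s)=\sum_sw_s(\s^j)\big(g(\s^j,s)-g(\s,s)\big)+\big(m_n(\s^j)-m_n(\s)\big)\partial_ng(\s).
\]
As $|h_{jn}|\le K_0$, we have $w_s(\s^j)\lesssim w_s(\s)$. Hence
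\[
(\partial_j\bar g)^2\lesssim\sum_sw_s(\s)\big(\partial_jg(\s,s)\big)^2+M_{jn}^2(\partial_ng)^2 .
\]
For the same reason, the factors $1-m_j^2$ of the two systems differ by a bounded ratio. By \eqref{M}, $\sum_jM_{jn}^2\lesssim1-m_n^2$. Summing over $j$ and using \eqref{dom}, we get $\EE_{n-1}(\bar g)\lesssim\EE_n(g)$.

So $\|\bar g\|_{n-1}\lesssim\|g\|_n$, and \eqref{split} yields
\[
\pi_n(fg)^2\lesssim\big(\chi_{n-1}(\Pi f)+\la\pi_n(f^2)\big)\|g\|_n^2 .
\]
Take the supremum over $g$, and then the expectation.
\end{proof}

\begin{lemma}\label{upper}
For every $\b$, $\lim_{t\uparrow\infty}\limsup_{N\uparrow\infty}C_N(\b,t)\le q_*(\b)$.
\end{lemma}

\begin{proof}
By \eqref{mono} and a diagonal argument, there is a subsequence along which $C_N(\b,t)\to C(t)$ for all $t$, and $q\equiv\lim_{t\uparrow\infty}C(t)$ is at least the double limit. It suffices to prove $q\le\psi(\xi'(q))$, since \eqref{fix} then has a solution in $[q,1)$.

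Take $n=N$ and $s>0$. Let $y\equiv P_sz$, where $P_s$ is the semigroup of $H_{N-1}$. We apply Lemma \ref{cavity} to $f\equiv\s_N-\tanh y$, for which
\[
\Pi f=u(z,y)\equiv e^{-v/2}(\sinh z-\cosh z\tanh y),\qquad v=\xi'(1).
\]
By symmetry among the sites, $\E\chi_N(\s_N)=\hE R_\theta\ge q-o(1)$. The triangle inequality therefore gives
\begin{equation}\label{tri}
\sqrt q\le\big(\E\,\pi_{N-1}(e^{-v/2}\cosh z\,\tanh^2y)\big)^{1/2}+K\big(\la+\E\chi_{N-1}(u(z,y))\big)^{1/2}+o(1).
\end{equation}

Work under $\hP_{N-1}$, and condition on $H_{N-1}$ and the trajectory. The vector
\[
\big(z(\s(0)),\,y(\s(0)),\,z(\s(t)),\,y(\s(t))\big)
\]
is then centred Gaussian. The field $z$ has covariance $\xi'(R)+O(1/N)$. So, up to $O(1/N)$, the covariance of the second and fourth entries is the conditional mean of $\xi'(R(\tau,\tau'))$, where $\tau,\tau'$ come from independent runs of duration $s$ started at $\s(0)$ and $\s(t)$. By reversibility, $R(\tau,\tau')$ has the law of $R_{t+2s}$. By Lemma \ref{conc}, this covariance tends in probability to $\xi'(C(t+2s))$. In the same way, apart from the two variances equal to $v$, all entries of the covariance matrix tend to $\xi'(C(r))$ with $r\in\{s,2s,t,t+s,t+2s\}$.

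Both expectations in \eqref{tri} are averages of bounded continuous functions of this matrix, with $t=\theta$. Let $N\uparrow\infty$, then $\la\downarrow0$, then $s\uparrow\infty$. The matrix tends to that of $(Y+Y_1,Y,Y+Y_2,Y)$, where $Y,Y_1,Y_2$ are independent centred Gaussians with variances $\g\equiv\xi'(q)$, $v-\g$ and $v-\g$. Now
\[
\E[u(Y+Y_1,Y)\mid Y]=e^{-\g/2}(\sinh Y-\cosh Y\tanh Y)=0,
\]
so the second term in \eqref{tri} vanishes. By Fact IV, the first expectation tends to $e^{-\g/2}\E[\cosh Y\tanh^2Y]=\psi(\g)$.
\end{proof}

We can now prove (i). By Lemmata \ref{conc} and \ref{upper}, there is $t_0$ such that $\hP_n(|R_{t_0}|>r)\le e^{-c\sqrt N}$, where $r\equiv q_*+\e/2$. The continuity in $\b$ from Lemma \ref{conc}, together with \eqref{mono}, makes this uniform on compact subsets of $[0,\b_d)$. For $t\ge t_0$ and even $k$, \eqref{mono} and Markov's inequality give
\[
\hP_n\big(|R_t|>r+\e/2\big)\le\big(r^k+e^{-c\sqrt N}\big)(r+\e/2)^{-k}.
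\]
Take $k$ of order $N^{1/4}$. \qed

\subsection{The Franz--Parisi potential, and proof of part (iii) of Proposition \ref{key}}

For an interval $I$, write $\pi(\s;I)\equiv\pi(\{\tau:R(\s,\tau)\in I\})$.

\begin{lemma}\label{FP}
Let $I\subset[0,1]$ be a closed interval and $\eta>0$. With $\hP$-probability at least $1-e^{-cN}$,
\[
N^{-1}\ln\pi(\s(0);I)\le\max_IV+\eta .
\]
If $\b>\b_d$ and $q_-$ lies in the interior of $I$, then $N^{-1}\ln\pi(\s(0);I)\ge V(q_-)-\eta$ with the same probability.
\end{lemma}

\begin{proof}
Take $\s(0)=(1,\dots,1)$ and write $R=R(\s(0),\tau)$. Then $H_N(\tau)=W(\tau)+\b Nf_N(R)$, where $W$ is the Hamiltonian with couplings $W_A$. For later use we introduce a parameter $b$ and set
\[
\phi_N(b)\equiv\frac1N\ln2^{-N}\sum_{\tau:R\in I}e^{bW(\tau)+\b^2Nf_N(R)-\b^2N/2},
\]
so that $\phi_N(\b)=N^{-1}\ln\pi(\s(0);I)$. By Fact II, this free energy and all others below concentrate at exponential speed.

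Cover $I$ by short intervals. On the one centred at $r$, replace $\b^2f_N(R)$ by $\xi(r)+\xi'(r)(R-r)$ and drop the constraint on $R$. What remains is the model in the external field $\xi'(r)$. In the notation of Fact I, we get
\begin{equation}\label{Vb}
\limsup_N\hE\phi_N(b)\le\max_{r\in I}V(r,b),\qquad
V(r,b)\equiv F_r(b,\xi'(r))-r\xi'(r)+\xi(r)-\tfrac12\b^2 .
\end{equation}
With $\g=\xi'(r)$,
\begin{equation}\label{Vexp}
V(r,\b)=\E\ln\cosh(\g+\sqrt\g X)-\tfrac12\g(1+r)+\tfrac12\xi(r).
\end{equation}
By Fact IV, the first term has derivative $(1+\psi(\g))/2$ in $\g$. Differentiating in $r$ shows that $V(r,\b)=V(r)$, which proves the upper bound.

For the lower bound put $q\equiv q_-$ and $h\equiv\xi'(q)$. We check the criterion of Fact I with $b=\b$ and $r=q$. The variable $Y_q$ is Gaussian with mean and variance $h$. Its symmetrised law therefore has density $e^{-h/2}\cosh y$ with respect to $\mathcal N(0,h)$. After time $q$, the process $Y$ is the Doob transform of a time-changed Brownian motion by $\cosh$. So for $s\ge q$ the same description holds with $\xi'(s)$ in place of $h$, and $\tanh Y_s$ is a martingale. By Fact IV and the definition of $q_-$,
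\[
\Gamma(s)=\psi(\xi'(s))\le s\qquad(s\ge q),
\]
with equality at $q$. In particular, $\xi''(q)\psi'(h)\le1$. For $s\le q$, the Hermite expansion gives
\[
\Gamma(s)=\sum_{k\ge0}\frac{\xi'(s)^k}{k!}\big(\E\tanh^{(k)}Y_q\big)^2 .
\]
This is convex in $s$, and its left derivative at $q$ is $\xi''(q)\E\cosh^{-4}Y_q=\xi''(q)\psi'(h)\le1$. Hence $\Gamma(s)\ge s$ for $s\le q$. The criterion holds, and $F(\b,h)=F_q(\b,h)$.

We also have $F(\b,\cdot)\le F_q(\b,\cdot)$ everywhere, and $\partial_hF_q(\b,h)=\psi(h)=q$. By the exponential Chebyshev inequality, for each $\e>0$ the configurations with $|R-q|>\e$ make an exponentially small relative contribution to the model in the field $h$. On the others, $\xi(R)\ge\xi(q)+h(R-q)$ when $\e<q$. This gives $\liminf_N\hE\phi_N(\b)\ge V(q)$.
\end{proof}

To prove (iii), let $0<\b<\b_c$. For $r>0$, $V(r)/\b^2$ is strictly increasing in $\b$, so $V<0$ on $(0,1]$. Split $\ZZ=\ZZ'+\ZZ''$, where $\ZZ'\equiv\pi(\s(0);(-\e,\e))$. Given $\s(0)$, the mean of $\pi(\tau)$ under $\hP$ is $2^{-N}e^{\b^2Nf_N(R)}$.

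Then $\ZZ''\to0$ in $\hP$-probability. For $R\ge\e$ this is Lemma \ref{FP}. For $R\le-\e$ it follows by symmetry if $p$ is even, and from the first moment if $p$ is odd. Next, $N|f_N(R)|\lesssim N\rho^3$ by \eqref{newton}. For uniform $\tau$, the variable $\sqrt NR$ is sub-Gaussian. So $N\rho^3\to0$ in probability, and $N\rho^3\lesssim\e(NR^2+1)$ on $\{|R|<\e\}$. For small $\e$, uniform integrability gives $\hE\ZZ'\to1$.

Since $\hE[1/\ZZ]=1$, we conclude that
\[
\hE\big[\min(\ZZ,3)+1/\ZZ-2\big]\le o(1).
\]
The integrand is non-negative, and bounded away from zero outside any neighbourhood of $\ZZ=1$. Thus $\ZZ\to1$ under $\hP$, and $\E|\ZZ-1|=2\hE(1-1/\ZZ)_+\to0$. \qed

\subsection{A slow variable, and proof of part (ii) of Proposition \ref{key}}\label{slow}

Let $\b>\b_d$ and $q\equiv q_-$. By analyticity, $V$ is strictly decreasing on $[q,1]$, and strictly increasing on $[q-3\delta,q]$ for all small $\delta\in(0,q/4)$. Fix such a $\delta$, and define
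\[
D(\s)\equiv\{\tau:R(\s,\tau)\ge q-2\delta\},\qquad \nu_\s\equiv G_\b(\,\cdot\mid D(\s)).
\]

\begin{lemma}\label{cap}
For $\s=\s(0)$, in $\hP$-probability,
\[
N^{-1}\ln\pi(D(\s))\to V(q),\qquad \nu_\s\big(|R(\s,\cdot)-q|\big)\to0,\qquad N^{-1}\nu_\s(H_N)\to\b .
\]
Moreover, $\hE\,\nu_\s^{\otimes2}\big(R(\tau,\tau')^p\big)\to q^p$.
\end{lemma}

\begin{proof}
The first two limits follow from Lemma \ref{FP}, since $q$ is the only maximiser of $V$ on $I\equiv[q-2\delta,1]$. For the same reason, the bound in \eqref{Vb} is differentiable at $b=\b$. Gaussian integration by parts and \eqref{fix} show that its derivative there is $\partial_bV(q,\b)=\b(1-q^p)$. The functions $\phi_N$ are convex, and attain this bound asymptotically at $\b$. Hence
\[
N^{-1}\nu_\s(W)=\phi_N'(\b)\to\b(1-q^p)
\]
in probability, and the expectations converge as well. As $H_N=W+\b Nf_N(R)$, this gives the third limit. The last follows from the integration by parts formula $\hE\phi_N'(\b)=\b\big(1-\hE\,\nu_\s^{\otimes2}(f_N(R(\tau,\tau')))\big)$.
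\end{proof}

The point $\s(0)$ is not a typical sample of $\nu_{\s(0)}$, so a barrier around it does not by itself trap the dynamics. We look at the barrier from the moving point instead. Put $4\eta\equiv V(q)-V(q-\delta)$, and call $\s$ \emph{good} if
\begin{equation}\label{good}
\pi(\s;[q-\delta,q+\delta])\ge e^{N(V(q)-\eta)},\qquad
\pi(\s;[q-3\delta,q-\delta])\le e^{N(V(q)-3\eta)}.
\end{equation}
By Lemma \ref{FP}, $\s(0)$ is good with $\hP$-probability at least $1-e^{-c_0N}$, for some $c_0>0$. If $\s$ is good and $\s'$ differs from it in one spin, then
\begin{equation}\label{step}
\pi\big(D(\s)\,\triangle\,D(\s')\big)\le e^{-2\eta N}\pi(D(\s)).
\end{equation}
By stationarity, the process visits a point that is not good before time $t$ with probability at most $(1+Nt)e^{-c_0N}$. It makes at most $Nt$ jumps on average. So for $c<\min(c_0,2\eta)$,
\begin{equation}\label{frozen}
\sup_{t\le e^{cN}}\hE\|\nu_{\s(t)}-\nu_{\s(0)}\|_\TV\to0 .
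\end{equation}

Let $k=p$ if $p$ is odd, and $k=1$ if $p$ is even. In the space of tensor-valued functions in $L^2(\hP)$, consider
\[
S(\s)\equiv(\s/\sqrt N)^{\otimes k},\qquad \Theta(\s)\equiv\nu_\s(S).
\]
Lemma \ref{cap}, with Jensen's inequality when $p$ is even, gives $(S,\Theta)\to q^k$ and $(\Theta,\Theta)\le q^k+o(1)$. By \eqref{frozen}, $P_t\Theta-\Theta\to0$ uniformly in $t\le e^{cN}$. Since $P_t$ is positive semi-definite,
\[
0\le\big(S-\Theta,P_t(S-\Theta)\big)=\hE R_t^k-2(S,\Theta)+(\Theta,\Theta)+o(1)\le\hE R_t^k-q^k+o(1).
\]
This proves (ii), and completes the proof of Theorem \ref{T1}. \qed

\section{\bf Proof of Theorem \ref{T2}.}

In this section $\la\equiv N^{-3}$. A superscript $b$ indicates that the inverse temperature is $b$, and $U^b\equiv H_N-bN$. Part (i) rests on the following estimate.

\begin{proposition}\label{energy}
For every $\b_0<\b_d$ there is $K$ such that $\E\chi^b(U^b)\le KN^{-1/4}$ for all $b\le\b_0$.
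\end{proposition}

\begin{proof}[Proof of part (i) of Theorem \ref{T2}]
Write $b=b(s)\equiv\b s/T$, and note that $\partial_b\pi^b=U^b\pi^b$. Fix $t\le T$ and a function $g_t$ with $|g_t|\le1$. For $s\le t$, let $g_s$ solve the backward equation $\partial_sg_s+L^bg_s=0$. Then $|g_s|\le1$ and $\mu_t(g_t)=\pi^0(g_0)$. Moreover,
\[
\frac d{ds}\pi^b(g_s)=\dot b\,\pi^b(U^bg_s),\qquad
\frac d{ds}\pi^b(g_s^2)=\dot b\,\pi^b(U^bg_s^2)+2\EE^b(g_s).
\]
The second identity gives
\[
2\int_0^t\EE^b(g_s)\,ds\le\Delta\equiv\pi^{b(t)}(1)+\int_0^\b\pi^b(|U^b|)\,db .
\]
Under the planted law, $U^b(\s(0))$ is centred with variance $N$, so $\E\Delta\le1+\b\sqrt N$. Now integrate the first identity, use \eqref{chi} and Cauchy--Schwarz, and take the supremum over $g_t$:
\[
\|\pi^{b(t)}-\mu_t\|_1\le\Big(\int_0^\b\chi^b(U^b)\,db\Big)^{1/2}\Big(\int_0^\b\pi^b(1)\,db+\frac{\b\Delta}{2\la T}\Big)^{1/2}.
\]
As $\la T\ge\sqrt N$, Cauchy--Schwarz and Proposition \ref{energy} bound the expectation by $KN^{-1/8}$. Finally, $\|G_{b(t)}-\pi^{b(t)}\|_1=|1-\pi^{b(t)}(1)|\le\|\mu_t-\pi^{b(t)}\|_1$.
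\end{proof}

In the next two subsections the inverse temperature is $\b\le\b_0$, and all estimates are uniform in $\b$.

\subsection{The overlap at polynomial times}

Write $\rho_\theta\equiv|R_\theta|+N^{-1/2}$. Let $y_j(n)\equiv\E\chi_n(\s_B)$, where $B$ is any set of $j$ sites.

\begin{lemma}\label{six}
For $N-5\le n\le N$ we have $\hE_n\rho_\theta^6\le KN^{-3}$. Also, $y_j(N-1)\le KN^{-2j/3}$ for $j=2,4$.
\end{lemma}

\begin{proof}
Let $B$ consist of the last $j\le6$ sites of the system of size $n$. For $\s\in S_{n-j}$ and $s\in\{-1,1\}^B$,
\[
\b H_n(\s,s)=\b H_{n-j}(\s)+\sum_{\emptyset\ne E\subset B}s_Ez_E(\s).
\]
The Gaussian fields $z_E$ are independent of each other and of $H_{n-j}$, and vanish if $|E|>p$. For $|E|=d\le p$, \eqref{newton} bounds the covariance $\kappa_E$ of $z_E(\s)$ and $z_E(\tau)$ by
\[
|\kappa_E|\lesssim N^{1-d}\rho^{p-d}\le\rho^{p+d-2}\lesssim\rho^{4d/3}.
\]
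The last step uses $d/3\le p/3\le p-2$. Averaging over these fields,
\[
\E_z\big[(\Pi^j\s_B)(\s)\,(\Pi^j\s_B)(\tau)\big]=2^{-j}\sum_ss_B\prod_E(\cosh\kappa_E+s_E\sinh\kappa_E).
\]
Expand the product. A term survives the sum over $s$ only if the sets $E$ that contribute a factor $\sinh\kappa_E$ cover $B$. The expression is therefore $O(\rho^{4j/3})$.

We now apply Lemma \ref{cavity} $j$ times. The intermediate functions have bounded fourth moments, being sums of exponentials of Gaussians that have bounded variance and are independent of the remaining system. This gives
\begin{equation}\label{yj}
y_j(n)\lesssim N^{-3}+\hE_{n-j}\,\rho_\theta^{4j/3}.
\end{equation}

Put $x_n\equiv\hE_n\rho_\theta^6$. Expand $R_\theta^6$, and sort the terms by the number $j$ of sites that occur an odd number of times. Using \eqref{yj} and $N^{-1/2}\le\rho_\theta$,
\[
x_n\lesssim N^{-3}+\sum_{j=2,4,6}N^{-(6-j)/2}y_j(n)\lesssim N^{-3}+\sum_{j=2,4,6}\hE_{n-j}\,\rho_\theta^{6+j/3}.
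\]
By Proposition \ref{key}(i), $\hP_{n-j}(\rho_\theta>\e)\le\la t_0+N^{-10}$ with $t_0=t_0(\e)$. The implicit constants above do not depend on $\e$. A small fixed $\e$ therefore gives
\[
x_n\le KN^{-3}+\tfrac12\max_{j=2,4,6}x_{n-j}.
\]
Iterating $\lfloor N^{1/4}/12\rfloor$ times proves the first claim. The second follows from \eqref{yj} and H\"older's inequality.
\end{proof}

\subsection{The slow part of the energy: proof of Proposition \ref{energy}}

Let $\langle\cdot\rangle_n$ be the Gibbs average of $\b H_n$, and put $\chi_n^\circ(f)\equiv\chi_n(f-\langle f\rangle_n)$. The square root of $\chi_n^\circ$ is again a seminorm. With $U\equiv U^\b$,
\begin{equation}\label{two}
\E\chi(U)=\E\chi^\circ(H_N)+\hE\langle U\rangle^2 .
\end{equation}

\emph{The first term.} Put $h\equiv h_N$, so that $z=\b h$. As $pH_N=\sum_i\s_ih_i$,
\begin{equation}\label{sum}
\E\chi^\circ(H_N)\le N^2\,\E\chi^\circ(\s_Nh).
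\end{equation}
Let $\alpha\equiv\langle\s_Nh\rangle=\langle h\sinh z\rangle_{N-1}/\langle\cosh z\rangle_{N-1}$. The function
\[
\Pi(\s_Nh-\alpha)=e^{-v/2}(h\sinh z-\alpha\cosh z)
\]
has mean zero under $\langle\cdot\rangle_{N-1}$. So Lemma \ref{cavity} gives
\begin{equation}\label{alpha}
\E\chi^\circ(\s_Nh)\lesssim N^{-3}+\E\chi^\circ_{N-1}(h\sinh z)+\E\big[\alpha^2\chi_{N-1}^\circ(\cosh z)\big].
\end{equation}

Let $\varphi(h)$ be either $h\sinh\b h$ or $\cosh\b h$. The correlation coefficient of $h(\s)$ and $h(\tau)$ is
\[
r\equiv\binom{N-1}{p-1}^{-1}\sum_{|B|=p-1}\s_B\tau_B,\qquad |r|\lesssim\rho^{p-1}.
\]
Since $\varphi$ is even, Mehler's formula gives $\E[\varphi(h(\s))\varphi(h(\tau))]=\sum_{k\ge0}d_kr^{2k}$, with $d_k\ge0$ and $\sum_kd_k\lesssim1$. Write $r_t$ for the value of $r$ at $(\s(0),\s(t))$. Then
\[
\E\chi^\circ_{N-1}(\varphi(h))=\sum_{k\ge1}d_k\,\hE_{N-1}\big[r_\theta^{2k}-r_\infty^{2k}\big]
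\lesssim\hE_{N-1}\big[r_\theta^2-r_\infty^2\big]+\hE_{N-1}r_\theta^4 .
\]
By Lemma \ref{six}, the last term is $O(N^{-3})$, and so is the first if $p\ge4$. If $p=3$, expand $r^2$ in products $\s_B\tau_B$. The constant term cancels in the difference. The coefficients with $|B|=2$ sum to $O(1/N)$, and those with $|B|=4$ sum to at most one. The first term is thus $\lesssim N^{-1}y_2(N-1)+y_4(N-1)$. In all cases,
\[
\E\chi^\circ_{N-1}(\varphi(h))\le KN^{-7/3}.
\]

We have $|\alpha|\le\langle|h|\cosh z\rangle_{N-1}$, so all moments of $\alpha$ given $H_{N-1}$ are bounded. Also, $\chi^\circ_{N-1}(\cosh z)\le\pi_{N-1}(\cosh^2z)$. Hence the event $\{\alpha^2>N^{1/12}\}$ contributes $O(N^{-3})$ to \eqref{alpha}. So \eqref{alpha} is at most $KN^{1/12-7/3}=KN^{-9/4}$, and \eqref{sum} is at most $KN^{-1/4}$.

\emph{The second term.} Let $\s^0\equiv\s(0)$, and let $\s^1,\s^2,\s^3$ be independent Gibbs samples. Under $\hP$ these four points are exchangeable. Put $\omega_{kl}\equiv Nf_N(R(\s^k,\s^l))$. Given $\s^0$, the variable $U(\s^0)$ is centred Gaussian, and its covariance with $H_N(\tau)$ is $Nf_N(R(\s^0,\tau))$. Integrate by parts, exchange $\s^0$ and $\s^1$, and integrate by parts again:
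\begin{align*}
\hE\langle U\rangle^2=\hE[U(\s^0)U(\s^1)]&=\hE\omega_{01}+\b\,\hE\big[U(\s^1)(\omega_{01}-\omega_{02})\big]\\
&=\hE\omega_{01}+\b^2\,\hE\big[(\omega_{01}-\omega_{12})(\omega_{01}+\omega_{02}-2\omega_{03})\big].
\end{align*}
By \eqref{newton}, \eqref{mono} and Lemma \ref{six}, $\hE\omega_{01}^2\lesssim N^2\,\hE\rho_\theta^6\le K/N$. The second term in \eqref{two} is therefore at most $KN^{-1/2}$. \qed

\subsection{Falling out of equilibrium: proof of part (ii) of Theorem \ref{T2}}

Choose a regular $b$ with $\b_d<b<\min(\b,\b_c)$, and let $b'\equiv b+\e$ with $\e>0$ small. Let $\zeta(b)$ be the value of $V(q_*)$ at inverse temperature $b$. Near $b$ the root $q_*$ is simple and smooth. At a solution of \eqref{fix}, the right-hand side of \eqref{Vexp} is stationary in $\g$ and in $r$ separately. Hence $\zeta'(b)=b\,q_*(b)^p>0$, and for small $\e$,
\begin{equation}\label{gap}
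\zeta(b')-\e^2/2>\zeta(b).
\end{equation}
Let $D(\s)$ and the notion of a good point refer to $b$. Put $\Lambda(\s)\equiv N^{-1}\ln\pi^b(D(\s))$. By Proposition \ref{key}(iii), the limits in probability of Lemma \ref{cap} also hold under $\P$, at both $b$ and $b'$.

First let $\s\sim G_{b'}$. Since $q_*(b')\ge q_*(b)$, we may choose the corresponding set $D'(\s)$ for $b'$ inside $D(\s)$. We have $\pi^b=\pi^{b'}\exp(-\e U^{b'}-\e^2N/2)$. Jensen's inequality on $D'(\s)$ and Lemma \ref{cap} give, in probability,
\begin{equation}\label{L1}
\Lambda(\s)\ge\zeta(b')-\e^2/2-o(1).
\end{equation}

Next, start from $G_b$ and run the part of the annealing that leads from $b$ to $b'$. Call its kernel $Q$. The density $f_s$ of its law with respect to $\pi^{b(s)}$ solves $\partial_sf_s=L^{b(s)}f_s-\dot b\,U^{b(s)}f_s$. On $\Omega_N$ we have $|U^{b(s)}|\lesssim N$. By the maximum principle, the law at time $s$ is at most $e^{K\e N}G_{b(s)}$. Likewise $G_{b(s)}\le e^{K\e N}G_b$, with $K$ independent of $\e$.

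By Markov's inequality and Proposition \ref{key}(iii), with probability tending to one the points that are not good have $G_b$-mass at most $e^{-c_0N/2}$. The process then visits such a point with probability at most $(1+NT)e^{2K\e N-c_0N/2}$. If $\e$ and $c$ are small and $T\le e^{cN}$, this tends to zero, and \eqref{step} shows that $\Lambda$ changes by $o(1)$ along the trajectory. By Lemma \ref{cap}, its final value is $\zeta(b)+o(1)$.

Comparing this with \eqref{gap} and \eqref{L1}, we get $\E\|G_bQ-G_{b'}\|_\TV\to1$. Let $t,t'$ be the times at which the annealing reaches $b,b'$. Since $\mu_{t'}=\mu_tQ$,
\[
\|G_bQ-G_{b'}\|_\TV\le\|\mu_t-G_b\|_\TV+\|\mu_{t'}-G_{b'}\|_\TV .
\]
This completes the proof of Theorem \ref{T2}. \qed

\section{\bf Proof of Theorem \ref{T3}.}

Let $\b_d<\b<\b_c$. We use the notation of Section \ref{slow} and put $\bar q\equiv q-2\delta$. In addition to \eqref{good}, we now require a good point to satisfy
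\begin{equation}\label{good2}
\pi(\s;[\bar q^2/2,1])\le e^{-c_1N}.
\end{equation}
As $V<0$ on $(0,1]$, Lemma \ref{FP} shows that for small $c_1>0$ the point $\s(0)$ is still good outside an event of exponentially small $\hP$-probability. By Markov's inequality and $\ZZ\to1$, the good points have Gibbs mass at least $1-e^{-cN}$ with $\P$-probability tending to one.

Join two good points if their Hamming distance is at most $\delta N/2$, and let the $\CC_j$ be the connected components. They are separated as required. It remains to find their centres and to bound their masses. For a set $E\subset S_N$, let $x_E$ be the barycentre of $G_\b(\cdot\mid E)$, and let $|x|_N^2\equiv R(x,x)$.

Fix $\s\in\CC_j$ and start with $E\equiv\{\tau:|R(\s,\tau)-q|\le\delta\}$. Suppose that, for some $\s'\in S_N$, the variance of $R(\s',\cdot)$ under $G_\b(\cdot\mid E)$ exceeds $\delta^2/16$. Split $E$ into the at most $N+1$ level sets $E'$ of $R(\s',\cdot)$. The weighted average of $|x_{E'}|_N^2$ then exceeds $|x_E|_N^2+\delta^2/16$. So some $E'$ of relative mass at least $N^{-2}$ satisfies $|x_{E'}|_N^2\ge|x_E|_N^2+\delta^2/32$. Replace $E$ by $E'$ and repeat. After at most $32/\delta^2$ steps we obtain a set $E$ with
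\[
\pi(E)\ge N^{-K}e^{N(V(q)-\eta)},\qquad R(\s,x_E)\ge q-\delta,
\]
on which every $R(\s',\cdot)$ has variance at most $\delta^2/16$.

If $\s'$ is good, then
\[
R(\s',x_E)\notin[q-\tfrac52\delta,\,q-\tfrac32\delta].
\]
Otherwise Chebyshev's inequality would give $\pi(\s';[q-3\delta,q-\delta])\ge\frac34\pi(E)$, contradicting \eqref{good}. Between two joined points, $R(\cdot,x_E)$ changes by at most $\delta$, so it cannot cross this interval. Hence $R(\cdot,x_E)\ge\bar q$ on all of $\CC_j$, and we take $x_j\equiv x_E$.

By Cauchy--Schwarz, $|x_{\CC_j}|_N^2\ge\bar q^2$. Thus some $\s'\in\CC_j$ has $R(\s',x_{\CC_j})\ge\bar q^2$. At least a fraction $\bar q^2/2$ of the mass of $\CC_j$ then has overlap at least $\bar q^2/2$ with $\s'$. By \eqref{good2}, $\pi(\CC_j)\le2\bar q^{-2}e^{-c_1N}$. Since $\ZZ\to1$, the first assertion follows.

Now let $\b<\b_d$. On the event that $G_\b$ is $c$-shattered, put $x(\s)\equiv x_j$ on $\CC_j$ and $x(\s)\equiv0$ elsewhere. For fixed $t$, the stationary process stays in one set $\CC_j$ up to time $t$ with probability at least $1-(1+Nt)e^{-cN}$. Positivity of $P_t$, applied to $\s-c\,x(\s)$, gives
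\[
\E[R_t\mid J]\ge2c\,\langle R(\s,x(\s))\rangle-c^2-o(1)\ge c^2-o(1).
\]
As $\E[R_t\mid J]\ge0$ for all $J$, the probability of being $c$-shattered is at most $c^{-2}\E R_t+o(1)$. Let $N\uparrow\infty$, then $t\uparrow\infty$, and use Theorem \ref{T1}. \qed

\section{\bf Appendix}

The first fact combines the Parisi formula \cite{Tal,Pan} with the optimality condition for the Parisi functional \cite{AC,JT}, applied to a point mass. These results are usually stated for the covariance $NR^p$. Changing the covariance by $O(1)$ does not affect the limit, by Gaussian interpolation.

\medskip\noindent{\bf Fact I.} {\it Let $b\ge0$, $h\in\mathbb R$ and $\xi_b(s)\equiv b^2s^p$. The limit
\[
F(b,h)\equiv\lim_{N\uparrow\infty}\frac1N\E\ln2^{-N}\sum_\s e^{bH_N(\s)+h\sum_i\s_i}
\]
exists, and for every $r\in[0,1]$ it is at most
\[
F_r(b,h)\equiv\E\ln\cosh\big(h+\sqrt{\xi_b'(r)}\,X\big)+\tfrac12\big(\xi_b(1)-\xi_b(r)-(1-r)\xi_b'(r)\big).
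\]
With $B$ a standard Brownian motion, let
\[
dY_s=\mathbf 1_{\{s\ge r\}}\xi_b''(s)\tanh Y_s\,ds+\sqrt{\xi_b''(s)}\,dB_s,\quad Y_0=h,\qquad
\Gamma(s)\equiv\E\big[\E[\tanh Y_1\mid Y_s]^2\big].
\]
If $r$ minimises $u\mapsto\int_u^1\xi_b''(s)(\Gamma(s)-s)\,ds$ on $[0,1]$, then $F(b,h)=F_r(b,h)$.}

\medskip
The next two are the Gaussian concentration inequality and the Bernstein--Freedman inequality.

\medskip\noindent{\bf Fact II.} {\it An $\ell$-Lipschitz function of independent standard normal variables deviates from its mean by more than $u$ with probability at most $2e^{-u^2/(2\ell^2)}$.}

\medskip\noindent{\bf Fact III.} {\it If a martingale has jumps bounded by $a$ and predictable quadratic variation at most $s^2$, its final value differs from its initial value by more than $u$ with probability at most $2e^{-u^2/(2s^2+2au)}$.}

\medskip
The last fact follows from Gaussian integration by parts, since $\mathcal N(\g,\g)$ has density $e^{y-\g/2}$ with respect to $\mathcal N(0,\g)$.

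\medskip\noindent{\bf Fact IV.} {\it The function $\psi$ is analytic on $(0,\infty)$. It satisfies $\psi'(\g)=\E\cosh^{-4}(\g+\sqrt\g X)$ and
\[
\psi(\g)=\E\tanh^2(\g+\sqrt\g X)=e^{-\g/2}\,\E\big[\cosh(\sqrt\g X)\tanh^2(\sqrt\g X)\big].
\]}

\end{document}
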